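\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\operatorname{st}}
\newcommand{\pr}{\operatorname{pr}}

\title{A removal lemma for polynomial progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_0,\ldots,P_k\in\Z[y]$ have nonconstant differences. We prove that if subsets $A_0,\ldots,A_k$ of $\Z/N\Z$ contain $o(N^2)$ progressions $x+P_0(y),\ldots,x+P_k(y)$, then deleting $o(N)$ elements destroys all of them. This extends the arithmetic removal lemma to all polynomial progressions and all moduli. We prove the analogous result in the integers when the differences have a common degree, and we determine the progressions for which the bounds modulo primes are polynomial.
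\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem has been strengthened in two well-known directions: to the arithmetic removal lemma, and to the polynomial Szemer\'edi theorem. It is natural to ask whether there is a removal lemma for polynomial progressions. We show that in cyclic groups the answer is always yes.

The triangle removal lemma of Ruzsa and Szemer\'edi~\cite{RS78} says that a graph with few triangles is close to a graph with none. Green~\cite{Gre05} proved an arithmetic version, for a single linear equation in a finite abelian group, and conjectured that it extends to systems of linear equations. Shapira~\cite{Sha10} and Kr\'al', Serra, and Vena~\cite{KSV12} proved his conjecture. Versions for more general abelian groups are due to Szegedy~\cite{Sze10}, Kr\'al', Serra, and Vena~\cite{KSV13}, and Candela, Szegedy, and Vena~\cite{CSV16}. These results on systems are obtained by encoding solutions as copies of a fixed hypergraph and applying hypergraph removal~\cite{Gow07,NRS06}. The encoding relies on linearity.

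Bergelson and Leibman~\cite{BL96} proved that every set of integers of positive upper density contains a progression
\begin{equation}\label{eq:prog}
x+P_0(y),\ x+P_1(y),\ \ldots,\ x+P_k(y)
\end{equation}
with $y\ne0$, provided that the integer polynomials $P_i$ vanish at $0$. For certain families, the number of progressions modulo a prime is now well understood. Peluse~\cite{Pel19} showed that if $P_0=0$ and $P_1,\ldots,P_k$ are linearly independent, then this number is asymptotically determined by the densities of the sets involved. Altman and Sawhney~\cite{AS25} treated a wider class of progressions, whose counts agree asymptotically with those of linear configurations. In these cases a removal lemma modulo primes follows from the linear one. Such a comparison is not available in general. It fails for $x,x+y,x+2y,x+y^2$, whose terms satisfy an additional quadratic relation; see Frantzikinakis~\cite{Fra08} and Kuca~\cite{Kuc23}. For moduli with small prime factors it fails even for $x,x+y^2$.

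Our main result covers every polynomial progression, in any number of variables, and every modulus. To our knowledge it is the first removal lemma for general nonlinear progressions.

\begin{theorem}\label{thm:main}
Let $k,r\ge1$, and let $P_0,\ldots,P_k\in\Z[y_1,\ldots,y_r]$ be such that $P_i-P_j$ is nonconstant for $i\ne j$. For every $\eps>0$ there is $\delta>0$ with the following property. Let $N\ge1$, let $A_0,\ldots,A_k\subseteq\Z/N\Z$ and $S\subseteq(\Z/N\Z)^r$, and suppose that at most $\delta N^{r+1}$ pairs $(x,y)$ satisfy
\begin{equation}\label{eq:config}
y\in S\qquad\text{and}\qquad x+P_i(y)\in A_i\quad(0\le i\le k).
\end{equation}
Then one can delete at most $\eps N$ elements from each $A_i$, and at most $\eps N^r$ elements from $S$, so that no pair satisfies \eqref{eq:config}. If $S=(\Z/N\Z)^r$, then nothing need be deleted from $S$.
\end{theorem}

The last sentence includes degenerate values of $y$. Suppose, for instance, that all $P_i$ vanish at $0$ and all $A_i$ equal $A$. Each element of $A$ gives a progression with $y=0$, so a set $A$ with $|A|>(k+1)\eps N$ contains more than $\delta N^{r+1}$ progressions. This is the polynomial Szemer\'edi theorem in $\Z/N\Z$. The set $S$ allows configurations that are not translation invariant, such as $y,x,x+y^2$.

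In the integers we obtain the following.

\begin{theorem}\label{thm:int}
Let $k,d\ge1$, and let $P_0,\ldots,P_k\in\Z[y]$ satisfy $\deg(P_i-P_j)=d$ for $i\ne j$. For every $\eps>0$ there is $\delta>0$ with the following property. Let $A_0,\ldots,A_k\subseteq\{1,\ldots,N\}$ and $S\subseteq\Z$, and suppose that at most $\delta N^{1+1/d}$ pairs $(x,y)\in\Z^2$ satisfy \eqref{eq:config}. Then one can delete at most $\eps N$ elements from each $A_i$, and at most $\eps N^{1/d}$ elements from $S$, so that no pair satisfies \eqref{eq:config}. If $S=\Z$, then nothing need be deleted from $S$.
\end{theorem}

Alon~\cite{Alo02} proved that the removal lemma for a graph has polynomial bounds exactly when the graph is bipartite. There is a similar dichotomy for polynomial progressions.

\begin{theorem}\label{thm:bounds}
Let $P_0=0,P_1,\ldots,P_k\in\Z[y]$ be distinct and vanish at $0$. Let $\delta(\eps)$ be the supremum of those $\delta\le1$ for which Theorem~\ref{thm:main} holds for all primes $N$ with $S=\Z/N\Z$. There are $C,c>0$ such that, for all sufficiently small $\eps$, we have $\delta(\eps)\ge\eps^C$ if $P_1,\ldots,P_k$ are linearly independent, and $\delta(\eps)\le\eps^{c\log(1/\eps)}$ otherwise.
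\end{theorem}

\begin{remark*}
Theorems~\ref{thm:main} and~\ref{thm:int} are proved by compactness, so we get no explicit $\delta$. We do not treat integer progressions whose differences have unequal degrees, or multidimensional configurations.
\end{remark*}

Section~\ref{sec:notation} sets up the objects we use, and Section~\ref{sec:sketch} outlines the argument.

\section{Notation and key definitions}\label{sec:notation}

The polynomials $P_0,\ldots,P_k$ are fixed, and implied constants may depend on them. We write $\E$ for averages and expectations, and $[M]=\{1,\ldots,M\}$. With $\Delta_hf(x)=f(x)\overline{f(x+h)}$, the Gowers norms on $\Z/N\Z$ are given by
\[\|f\|_{U^s}^{2^s}=\E_{x,h_1,\ldots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x).\]
The norm $U^s(I)$ on an interval $I$ is defined as in~\cite{GTZ12}.

We work with ultraproducts along a fixed nonprincipal ultrafilter. Ultraproducts of sets or functions are called \emph{internal}, and $\st$ denotes the standard part. An ultraproduct of nonempty finite sets carries its uniform Loeb probability measure. We use the following standard facts.
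\begin{itemize}
\item A bounded measurable function agrees almost everywhere with the standard part of a bounded internal function.
\item A null set lies in internal sets of arbitrarily small positive measure.
\item Fubini's theorem holds for the Loeb measure on a product.
\item If $K$ is a compact metric space, the standard part of an internal subset of ${}^*K$ is closed.
\end{itemize}

\begin{definition}\label{def:frame}
A \emph{frame} is a pair $(X,Y)$. Here $X={}^*\Z/N{}^*\Z$, where $N>0$ is divisible by every standard positive integer. The set $Y=\prod_{j=1}^r[\alpha_j,\beta_j]$ is a box in ${}^*\Z^r$, with every $\alpha_j\le0$ and every $\beta_j$ positive and unbounded. For $y\in Y$ put
\[t(y)=\Big(\st\frac{y_j-\alpha_j}{\beta_j-\alpha_j}\Big)_{1\le j\le r}\in[0,1]^r.\]
For bounded measurable functions $f_0,\ldots,f_k$ on $X$, put
\[\Lambda_y(f_0,\ldots,f_k)=\int_X\prod_{j=0}^kf_j(x+P_j(y))\,dx,\qquad \Lambda(f_0,\ldots,f_k)=\int_Y\Lambda_y(f_0,\ldots,f_k)\,dy.\]
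\end{definition}

In $\Lambda$ and $\Lambda_y$ we write sets in place of their indicator functions. For standard $q$, the residue of $(x,y)\in X\times Y$ modulo $q$ is well defined. This residue and $t(y)$ are independent and uniformly distributed.

\begin{definition}
A bounded internal function on $X$ is \emph{uniform} if its $U^s$-norm is infinitesimal for every standard $s$. A frame is \emph{controlled} if $\Lambda(\st f_0,\ldots,\st f_k)=0$ whenever the $f_j$ are bounded and internal and one of them is uniform.
\end{definition}

Our conventions for nilmanifolds $G/\Gamma$, rational filtrations, and polynomial sequences are those of~\cite{GT12}. In particular $G$ is connected and simply connected. Nilmanifolds are always standard. A \emph{limit polynomial sequence} is an ultraproduct of polynomial sequences adapted to one fixed filtration.

\begin{definition}
A \emph{nil-map} is a map $\pi\colon X\to G/\Gamma$ of the form $\pi(x)=\st(g(x){}^*\Gamma)$, where $g$ is a limit polynomial sequence with $g(x+N){}^*\Gamma=g(x){}^*\Gamma$ for all $x$. It is \emph{equivariant} if there is a homeomorphism $\sigma$ of $G/\Gamma$ with $\pi(x+1)=\sigma\pi(x)$ for all $x$. We write $\cZ$ for the $\sigma$-algebra on $X$ generated by all nil-maps.
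\end{definition}

A pair of nil-maps is a nil-map into the product nilmanifold, and it is equivariant if both maps are. The residue of $x$ modulo a standard $q$ is $\cZ$-measurable, since $x\mapsto x/q\in\R/\Z$ is a nil-map.

\section{Proof sketch}\label{sec:sketch}

Consider the case in which $S$ contains every $y$. A sequence of counterexamples gives sets $A_i\subseteq X$ with $\Lambda(A_0,\ldots,A_k)=0$. It is enough to find a null subset of $X$ that meets every progression in these sets. The difficulty is that the progressions to be destroyed form a null subset of $X\times Y$, which counting lemmas do not see.

By the inverse theorem for the Gowers norms, we may replace $A_i$ with the support $B_i$ of $\E(1_{A_i}\mid\cZ)$. Suppose first that all the $B_i$ are measurable with respect to a single nil-map $\pi$. The tuple
\[\psi(x,y)=\big(\pi(x+P_0(y)),\ldots,\pi(x+P_k(y))\big)\]
is a polynomial orbit, so it equidistributes on a union of homogeneous spaces. Moreover, \emph{every} value of $\psi$ lies on one of them. If all the terms of one progression are Lebesgue density points of the sets $B_i$, we can move it within its homogeneous space to get a set of progressions of positive measure. It therefore suffices to delete the points that are not density points. This use of ultraproducts and density points comes from Elek and Szegedy's proof of hypergraph removal~\cite{ES12}.

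In general $B_i$ depends on infinitely many nil-maps. We approximate it by the set $C_i$ on which its conditional probability, given one nil-map, is close to $1$. This device is familiar from the work of Furstenberg and Katznelson~\cite{FK78} and from Tao's infinitary proof of hypergraph removal~\cite{Tao07}. It requires that the coarse data of the whole progression reveal nothing new about the fine data of any single term. That statement, Proposition~\ref{prop:indep}, is the main step.

For translation-invariant linear patterns, the relevant homogeneous space is explicit and is invariant under the diagonal action, as in the counting lemma of Green and Tao~\cite{GT10}. For polynomial patterns these spaces are much harder to describe (see Leibman~\cite{Lei10}), and they vary with the size of $y$ and with its residues. We never compute them. By homogeneity, the independence we need can be checked on a single fiber of one of them. We choose a fiber coming from a standard value of $y$. There the terms of the progression are bounded translates of each other, so for an equivariant nil-map the coarse data of one term determine those of all the others.

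\subsection{Organization of the paper}
Section~\ref{sec:control} shows that the two frames we need are controlled. Section~\ref{sec:nil} contains the arguments on nilmanifolds. We prove Theorems~\ref{thm:main} and~\ref{thm:int} in Section~\ref{sec:main}, and Theorem~\ref{thm:bounds} in Section~\ref{sec:bounds}.

\section{Control for \texorpdfstring{$\Lambda$}{Lambda}}\label{sec:control}

The first lemma is the PET induction of Bergelson~\cite{Ber87}, in the several-variable form of Leibman~\cite{Lei05}. We give the proof because our modulus is highly composite.

\begin{lemma}\label{lem:cyclic}
If the differences $P_i-P_j$ with $i\ne j$ are nonconstant, then every frame with $Y=[0,N-1]^r$ is controlled.
\end{lemma}

\begin{proof}
Identify $Y$ with $X^r$. Let $d$ be the largest degree of a difference $P_i-P_j$. Every index belongs to a pair attaining this degree. By relabeling and translating $x$, we may therefore assume that the family is \emph{normalized}: $f_1$ is uniform, $P_0=0$, and $\deg P_1=d$. The \emph{leading form} of a polynomial is its homogeneous part of top degree. Let $w_e$ be the number of distinct leading forms of degree $e$ among $P_1,\ldots,P_k$. We induct on $d$, and then on $(w_d,\ldots,w_1)$ in lexicographic order.

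Suppose that $d=1$. By adding a term with the constant function $1$, we may assume that $k\ge2$. Choose $v\in\Z^r$ so that the integers $c_j=P_j(v)-P_j(0)$ are distinct. Replace $y$ by $y+nv$ and average over $n\in X$. Then $k$ applications of the Cauchy--Schwarz inequality in the variables $(x,n)$ give
\[\Big|\E_{x,y}\prod_jf_j(x+P_j(y))\Big|^{2^k}\le\E_{x}\,\E_{h_j\in(c_j-c_1)X\ (j\ne1)}\ \Delta_{h_0}\Delta_{h_2}\cdots\Delta_{h_k}f_1(x).\]
Averaging the summand over $x$ and any one $h_j$ gives a nonnegative quantity. We may thus enlarge the ranges of the $h_j$ to $X$ one at a time, at the cost of factors $[X:(c_j-c_1)X]\le|c_j-c_1|$. The right side is therefore $O(\|f_1\|_{U^k}^{2^k})$, which is infinitesimal.

Suppose that $d\ge2$, and put $u(x,y)=\prod_{j\ge1}f_j(x+P_j(y))$. For every standard $H$,
\[|\E_{x,y}f_0(x)u(x,y)|^2\le\|f_0\|_\infty^2\,\E_{h,h'\in[H]^r}\E_{x,y}\,u(x,y)\overline{u(x,y+h-h')}.\]
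Letting $H\to\infty$, it suffices to show that $\E_{x,y}u(x,y)\overline{u(x,y+h)}$ is infinitesimal for all $h\in\Z^r$ outside a proper algebraic subset. This average involves the polynomials $P_j(y)$ and $P_j(y+h)$ for $j\ge1$. For $h$ outside a proper algebraic subset, the only pairs among them with constant difference are $P_j(y),P_j(y+h)$ with $\deg P_j=1$. Merge the two functions attached to each such pair. The factor $f_1(x+P_1(y))$ is not affected.

If $P_1,\ldots,P_k$ all have the same leading form, then the differences in the new family have degree less than $d$, and the inductive hypothesis applies. Otherwise, choose $m\ge1$ such that $P_m$ has minimal degree $e$ and its leading form differs from that of $P_1$. Subtract $P_m(y)$ from every member of the new family. The resulting family is normalized, the numbers $w_{e'}$ with $e'>e$ are unchanged, and $w_e$ has dropped by one. The inductive hypothesis again applies.
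\end{proof}

In the integers we use a consequence of the concatenation theory of Tao and Ziegler~\cite{TZ16}, Peluse~\cite{Pel20}, and Kravitz, Kuca, and Leng~\cite{KKL24}. It follows from the one-dimensional case of the main theorem of~\cite{KKL24}. Under our hypothesis, the box norms in that theorem are taken along progressions of bounded step and length comparable to $M^d$, so they are dominated by a Gowers norm.

\begin{theorem}\label{thm:concat}
Let $P_0=0,P_1,\ldots,P_k$ be as in Theorem~\ref{thm:int}. There is $s\ge2$ such that for every $\eta>0$ there is $c>0$ with the following property. Let $M\ge1/c$ and $\eta M^d\le L\le\eta^{-1}M^d$, and let $f_0,\ldots,f_k\colon\Z\to\mathbf C$ be $1$-bounded and supported on $I=[-L,L]$. If
\[\Big|\sum_{x\in\Z}\E_{y\in[M]}\prod_jf_j(x+P_j(y))\Big|\ge\eta L,\]
then $\|f_j\|_{U^s(I)}\ge c$ for every $j$.
\end{theorem}

\begin{lemma}\label{lem:interval}
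Let the $P_j$ be as in Theorem~\ref{thm:concat}. Then every frame with $Y=[-M,M]$ and $M^d\asymp N$ is controlled.
\end{lemma}

\begin{proof}
Extend the $f_j$ periodically. Truncate $f_0$ to $[0,N-1]$, and the other functions to $I=[-L,L]$, where $L$ is a large standard multiple of $N$. This does not change the sum over progressions. If $f$ is uniform and $J\subseteq X$ is an arc, then $f1_J$ is uniform. Indeed, $1_J$ can be approximated in $L^{2^s}$ by trigonometric polynomials of standard degree, and for $s\ge2$ the $U^s$-norm is invariant under modulation. Splitting $I$ into $O(1)$ short intervals, we see that the truncation of a uniform function has infinitesimal $U^s(I)$-norm. Now apply Theorem~\ref{thm:concat} to the families $P_j(y)$ and $P_j(-y)$.
\end{proof}

We also need the inverse theorem of Green, Tao, and Ziegler~\cite{GTZ12}, in the periodic form proved for all moduli by Manners~\cite{Man14}. An earlier periodic form is due to Szegedy; see~\cite{CS14}.

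\begin{theorem}[\cite{Man14}]\label{thm:inverse}
For all $s\ge2$ and $\eta>0$ there are $c>0$ and a finite list of filtered nilmanifolds with the following property. Let $N\ge1$, and let $f\colon\Z/N\Z\to\mathbf C$ be $1$-bounded with $\|f\|_{U^s}\ge\eta$. Then there are $G/\Gamma$ in the list, a polynomial sequence $g$ with $g(x+N)\Gamma=g(x)\Gamma$ for all $x$, and a function $F$ on $G/\Gamma$ of Lipschitz norm at most $1/c$, such that $|\E_xf(x)F(g(x)\Gamma)|\ge c$.
\end{theorem}

\begin{lemma}\label{lem:char}
In a controlled frame, any bounded measurable $f_0,\ldots,f_k$ satisfy
\[\Lambda_y(f_0,\ldots,f_k)=\Lambda_y\big(\E(f_0\mid\cZ),\ldots,\E(f_k\mid\cZ)\big)\qquad\text{for almost every }y.\]
\end{lemma}

\begin{proof}
By multilinearity, it suffices to show that $\Lambda_y(f_0,\ldots,f_k)$ vanishes almost everywhere when some $f_i$ has $\E(f_i\mid\cZ)=0$. Choose bounded internal functions $\tilde f_j$ with $\st\tilde f_j=f_j$ almost everywhere. By Theorem~\ref{thm:inverse}, $\tilde f_i$ is uniform. Since $\E_h\|\Delta_h\tilde f_i\|_{U^s}^{2^s}=\|\tilde f_i\|_{U^{s+1}}^{2^{s+1}}$, the function $\Delta_h\tilde f_i$ is uniform for almost every $h\in X$. Hence
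\[\int_Y|\Lambda_y(f_0,\ldots,f_k)|^2\,dy=\int_X\Lambda(\st\Delta_h\tilde f_0,\ldots,\st\Delta_h\tilde f_k)\,dh=0.\qedhere\]
\end{proof}

\section{Polynomial progressions on nilmanifolds}\label{sec:nil}

Fix a frame $(X,Y)$. It need not be controlled in this section.

\subsection{Orbits}
We use the factorization theorem of Green and Tao~\cite[Theorem~10.2]{GT12}, as corrected in~\cite{GTerr}, in its limit form (compare~\cite[Appendix~D]{GTZ12}). The correction concerns boxes with a short side, which do not occur here.

\begin{theorem}\label{thm:factor}
Let $Q\subseteq{}^*\Z^m$ be a box with all sides unbounded, and let $g\colon{}^*\Z^m\to{}^*G$ be a limit polynomial sequence. Then $g=\tilde\epsilon g'\gamma$, where
\begin{itemize}
\item on $Q$, the sequence $\tilde\epsilon$ is bounded, and $\st\tilde\epsilon(n)$ is a continuous function of the standard part of the position of $n$ in $Q$, rescaled to $[0,1]^m$;
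\item $\gamma(n){}^*\Gamma$ is periodic with standard period, and its values are standard rational points;
\item $g'$ takes values in ${}^*H$ for a closed connected rational subgroup $H\le G$. It equidistributes in $H/(H\cap\Gamma)$ on every product of arithmetic progressions of positive measure in $Q$.
\end{itemize}
\end{theorem}

The last property persists when $H\cap\Gamma$ is replaced by a commensurable lattice. Indeed, by the equidistribution criterion of~\cite{GT12,GTerr}, a failure is witnessed by a horizontal character, and a standard multiple of a horizontal character for one lattice is a horizontal character for the other.

The next lemma records both where an orbit lies and how it is distributed. We allow $r=0$, in which case $Y$ is a point.

\begin{lemma}\label{lem:orbit}
Let $g\colon{}^*\Z^{1+r}\to{}^*G$ be a limit polynomial sequence with $g(x+N,y){}^*\Gamma=g(x,y){}^*\Gamma$ for all $x,y$. Define $\psi\colon X\times Y\to G/\Gamma$ by $\psi(x,y)=\st(g(x,y){}^*\Gamma)$. Then there are a standard $q\ge1$, a closed connected subgroup $H\le G$, a continuous map $\epsilon\colon[0,1]^r\to G$, and compact orbits $Hw_a$ for $a\in(\Z/q\Z)^{1+r}$, each with an $H$-invariant probability measure, such that the following holds. Let $O_{t,a}=\epsilon(t)Hw_a$, and let $\nu_{t,a}$ be the translate by $\epsilon(t)$ of the invariant measure on $Hw_a$.
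\begin{enumerate}
\item[(i)] For every $(x,y)\equiv a\pmod q$, we have $\psi(x,y)\in O_{t(y),a}$.
\item[(ii)] Let $q'$ be a standard multiple of $q$. For almost every $t$, the conditional law of $\psi$ given $t(y)=t$ and $(x,y)\equiv a'\pmod{q'}$ is $\nu_{t,a}$, where $a=a'\bmod q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:factor} on the box $[0,N^2)\times Y$. Let $q$ be a period of $\gamma\,{}^*\Gamma$, and let $w_a$ be its values. The stabilizer of $w_a$ in $H$ is commensurable with $H\cap\Gamma$. So $Hw_a$ is compact, and $g'w_a$ equidistributes in it on products of progressions of positive measure. Write $\st\tilde\epsilon(x,y)=\epsilon_1(\st(x/N^2),t(y))$, and set $\epsilon(t)=\epsilon_1(0,t)$.

Part (i) follows by representing $x\in X$ by an integer in $[0,N)$. For (ii), let $m$ be a standard positive integer. The interval $[0,N^2/m)$ is a union of full periods. The joint law of $\psi$, $t(y)$, and the residue modulo $q'$ may therefore be computed with $x$ ranging over this interval. Hence, for each continuous $\Psi$ and each box $J\subseteq[0,1]^r$,
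\[\E\big(\Psi(\psi)1_J(t(y))\bigm|(x,y)\equiv a'\bmod q'\big)=m\int_0^{1/m}\!\!\int_J\int_{Hw_a}\Psi(\epsilon_1(s,t)z)\,dz\,dt\,ds.\]
Now let $m\to\infty$.
\end{proof}

The modulus $q$ may be replaced by any standard multiple. The measure $\nu_{t,a}$ has support $O_{t,a}$ and is weakly continuous in $t$. The group $\epsilon(t)H\epsilon(t)^{-1}$, which does not depend on $a$, preserves $\nu_{t,a}$ and acts transitively on $O_{t,a}$. We will also use that a transitive action of a connected Lie group on a compact metric space has at most one invariant probability measure.

The following lifting construction is standard; variants appear in~\cite{GTZ12,Man14}.

\begin{lemma}\label{lem:equivariant}
Every nil-map is a continuous function of an equivariant nil-map.
\end{lemma}

\begin{proof}
Let $\pi(x)=\st(g(x){}^*\Gamma)$, with $g$ adapted to the filtration $(G_i)$. Let $\widetilde G$ be the group of polynomial sequences $\Z\to G$ adapted to $(G_i)$. Let $\widetilde\Gamma$ and $\widetilde G_i$ consist of the sequences with values in $\Gamma$ and in $G_i$ respectively. Taylor expansion shows that $\widetilde G/\widetilde\Gamma$ is a nilmanifold with rational filtration $(\widetilde G_i)$.

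Put $\tilde g(x)=g(x+\cdot)$. The $i$-fold derivatives of $\tilde g$ take values in ${}^*\widetilde G_i$, so $\tilde g$ is a limit polynomial sequence. Also $\tilde g(x)^{-1}\tilde g(x+N)\in{}^*\widetilde\Gamma$. Thus $\tilde g$ defines a nil-map $\tilde\pi$. The shift $\phi\mapsto\phi(\cdot+1)$ is an automorphism of $\widetilde G$ that preserves $\widetilde\Gamma$ and sends $\tilde g(x)$ to $\tilde g(x+1)$, so $\tilde\pi$ is equivariant. Evaluation at $0$ recovers $\pi$.
\end{proof}

Call a pair $(\pi,q)$ \emph{admissible} if $\pi$ is an equivariant nil-map and Lemma~\ref{lem:orbit}, with $r=0$, holds for $\pi$ with modulus $q$. Let $\cZ(\pi,q)$ be the $\sigma$-algebra generated by $\pi$ and $x\bmod q$. For $c\in\Z/q\Z$, let $m_c$ be the law of $\pi(x)$ given $x\equiv c\pmod q$, and let $Z_c$ be its support. Then $Z_c$ is a compact submanifold of $G/\Gamma$, on which $m_c$ has a smooth positive density. By (i) and the closedness of standard parts,
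\begin{equation}\label{eq:image}
Z_c=\{\pi(x):x\equiv c\bmod q\}.
\end{equation}
By (ii), the law of $\pi$ on any standard residue class contained in $c$ is again $m_c$.

Now suppose that Lemma~\ref{lem:orbit} is applied, with a modulus divisible by $q$, to a map into a product of nilmanifolds, one of whose coordinates is $\pi(x+P_i(y))$. Let $c$ be the residue of $x+P_i(y)$ modulo $q$ determined by $a$. Then, for every $t$,
\begin{equation}\label{eq:marginal}
\text{in this coordinate, $\nu_{t,a}$ has marginal $m_c$ and $O_{t,a}$ projects onto $Z_c$.}
\end{equation}
The statement about measures holds for almost every $t$, because $x+P_i(y)$ is uniformly distributed in its residue class for each fixed $y$. It extends to every $t$ by continuity. The statement about sets follows by taking supports.

\subsection{Conditional independence}

\begin{proposition}\label{prop:indep}
Let $(\pi,q)$ be admissible, and let $\Phi_0,\ldots,\Phi_k$ be bounded and $\cZ(\pi,q)$-measurable. Let $F$ be bounded and $\cZ$-measurable with $\E(F\mid\cZ(\pi,q))=0$. Then for each $i$,
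\[\Lambda_y(\Phi_0,\ldots,F\Phi_i,\ldots,\Phi_k)=0\qquad\text{for almost every }y.\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction to a single orbit.}
The function $F$ is measurable with respect to countably many nil-maps. By Lemma~\ref{lem:equivariant} and martingale convergence, we may assume that it is $\cZ(\pi',q')$-measurable. Here $\pi'=(\pi,\pi'')$ for an equivariant nil-map $\pi''$, the pair $(\pi',q')$ is admissible, and $q\mid q'$. Write $Z'_c$ and $m'_c$ for the associated manifolds and measures, and $\pr$ for the projection that forgets $\pi''$. Thus $\pr_*m'_c=m_c$ and $\pr Z_c'=Z_c$, and both depend only on $c\bmod q$.

Let $U(x,y)=F(x+P_i(y))\prod_j\Phi_j(x+P_j(y))$. We must show that $U(x,y)\overline{U(x',y)}$ has integral zero. Regard $(y,x')\in Y\times[0,N-1]$ as a new parameter, and rename it $y$. This gives a new frame, and we let $r$ denote its number of parameters. It then suffices to show that
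\begin{equation}\label{eq:goal}
\int_{X\times Y}U(x,y)\,\Theta(w(y),y\bmod q')\,dx\,dy=0,
\end{equation}
where $\Theta$ is a bounded Borel function and $w$ is the standard part of a limit polynomial orbit in a nilmanifold, depending on $y$ alone.

Apply Lemma~\ref{lem:orbit} to
\[\psi'(x,y)=\big(\pi'(x+P_0(y)),\ldots,\pi'(x+P_k(y)),w(y)\big).\]
After enlarging $q'$, we may take the modulus to be $q'$. Write $O'_{t,a,b}$ and $\nu'_{t,a,b}$ for the resulting orbits and measures, where $a$ is the residue of $x$ and $b\in\{0,\ldots,q'-1\}^r$ represents that of $y$. Given a point $u'=(u_0',\ldots,u_k',w)$, call $u=(\pr u_0',\ldots,\pr u_k',w)$ its \emph{coarse part}.

\medskip\noindent\textbf{Step 2: A fiber over a standard parameter.}

\begin{claim}\label{clm:fiber}
Under $\nu'_{t,a,b}$, the variables $u$ and $u_i'$ are conditionally independent given $u_i$. Moreover, for fixed $t$ and $b$, the law of $u$ depends only on $a\bmod q$.
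\end{claim}

Let $t_0=t(0)$. The measure $\nu'_{t,a,b}$ is the translate of $\nu'_{t_0,a,b}$ by $\epsilon(t)\epsilon(t_0)^{-1}$. This element does not depend on $a$, and it acts separately on each factor of the product nilmanifold. It therefore transforms each of $u$, $u'_i$, and $u_i$ by a homeomorphism. So it suffices to prove the claim for $t=t_0$.

Let $K=\epsilon(t_0)H\epsilon(t_0)^{-1}$ and $c=a+P_i(b)$. Let $O_a$ be the set of coarse parts of points of $O'_{t_0,a,b}$. The group $K$ acts transitively on $O'_{t_0,a,b}$. Through the relevant coordinates, it also acts transitively on $O_a$ and, by \eqref{eq:marginal}, on $Z'_c$ and $Z_c$. In each case it preserves the image of $\nu'_{t_0,a,b}$. Consider the compact $K$-invariant set
\[W=\{(u,z')\in O_a\times Z'_c:u_i=\pr z'\}.\]
We show that the $K$-equivariant map $O'_{t_0,a,b}\to W$ given by $u'\mapsto(u,u_i')$ is onto.

Let $\sigma$ be the homeomorphism with $\pi(x+1)=\sigma\pi(x)$. For $z\in Z_c$ put
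\[u^0(z)=\big(\sigma^{P_0(b)-P_i(b)}z,\ldots,\sigma^{P_k(b)-P_i(b)}z,\ w(b)\big).\]
The exponents here are standard integers. Let $z'\in Z'_c$ be any point with $\pr z'=z$. By \eqref{eq:image}, we have $z'=\pi'(x+P_i(b))$ for some $x\equiv a\pmod{q'}$. The point $b$ lies in $Y$ and $t(b)=t_0$, so $\psi'(x,b)\in O'_{t_0,a,b}$ by Lemma~\ref{lem:orbit}(i). The $i$-th coordinate of $\psi'(x,b)$ is $z'$, and its coarse part is $u^0(z)$. Thus $u^0(z)\in O_a$, and the image of our map contains the entire fiber of $W$ over $u^0(z)$. Since $K$ is transitive on $O_a$, the map is onto.

It follows that $W$ is a single $K$-orbit. It carries two $K$-invariant probability measures. One is the law of $(u,u_i')$. The other is the conditionally independent coupling of the laws of $u$ and $u_i'$ over $Z_c$, which is invariant by the uniqueness of disintegrations. The two measures must agree, and this is the first assertion of the claim.

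For the second, note that $O_a$ contains $u^0(Z_c)$, which depends only on $a\bmod q$. So if $a\equiv\tilde a\pmod q$, then the $K$-orbits $O_a$ and $O_{\tilde a}$ meet. They are therefore equal, as are their invariant probability measures. This proves the claim.

\medskip\noindent\textbf{Step 3: Averaging over residues.}
On the class $x\equiv c\pmod{q'}$, write $F(x)=F_c(\pi'(x))$. Let $\overline F_c\colon Z_c\to\mathbf C$ be the conditional expectation of $F_c$ given $\pr$, with respect to $m'_c$. The hypothesis on $F$ says that the average of $\overline F_c$, over the residues $c$ in any one class modulo $q$, vanishes $m_c$-almost everywhere.

By Lemma~\ref{lem:orbit}(ii), the integral \eqref{eq:goal} is an average over $t,a,b$ of integrals
\[\int F_{a+P_i(b)}(u_i')\,\Psi_{a,b}(u)\,d\nu'_{t,a,b}(u'),\]
where $\Psi_{a,b}$ is bounded and depends on $a$ only through $a\bmod q$. By the first part of Claim~\ref{clm:fiber}, we may replace $F_{a+P_i(b)}(u'_i)$ with $\overline F_{a+P_i(b)}(u_i)$. Now fix $t$ and $b$, and let $a$ range over one class modulo $q$. By the second part of the claim, only the function $\overline F_{a+P_i(b)}$ varies. Its average is zero almost everywhere for the law of $u_i$. This proves \eqref{eq:goal}.
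\end{proof}

\subsection{Density points}
Let $(\pi,q)$ be admissible and let $C\in\cZ(\pi,q)$. For each $c\in\Z/q\Z$ there is a Borel set $C^{(c)}\subseteq Z_c$ such that a point $x\equiv c$ lies in $C$ exactly when $\pi(x)\in C^{(c)}$. Let $C^\circ$ be the set of $x\in C$ for which $\pi(x)$ is a Lebesgue density point of $C^{(c)}$ in the manifold $Z_c$, where $c=x\bmod q$. By the Lebesgue density theorem, $C\setminus C^\circ$ is null.

\begin{proposition}\label{prop:density}
Let $(\pi,q)$ be admissible and let $C_0,\ldots,C_k\in\cZ(\pi,q)$. Suppose that some $(x_*,y_*)\in X\times Y$ satisfies $x_*+P_i(y_*)\in C_i^\circ$ for every $i$. Then
\[\Lambda(C_0,\ldots,C_k)>0\qquad\text{and}\qquad\Lambda_{y_*}(C_0,\ldots,C_k)>0.\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:orbit} to $\psi(x,y)=(\pi(x+P_i(y)))_{0\le i\le k}$, with a modulus divisible by $q$. Let $a$ be the residue of $(x_*,y_*)$, and put $t_*=t(y_*)$ and $u=\psi(x_*,y_*)$. By part (i) of the lemma, $u\in O_{t_*,a}$. Let $c_i$ be the residue of $x_*+P_i(y_*)$ modulo $q$, and put $D_i=C_i^{(c_i)}$ and $D=\prod_iD_i$.

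The Lie group $K=\epsilon(t_*)H\epsilon(t_*)^{-1}\le G^{k+1}$ acts transitively on $O_{t_*,a}$. By \eqref{eq:marginal}, it acts transitively on $Z_{c_i}$ through the $i$-th coordinate. Hence the orbit map $h\mapsto h_iu_i$ is a submersion from $K$ onto $Z_{c_i}$. A submersion is locally a coordinate projection, and $u_i$ is a density point of $D_i$. So the identity is a density point of $\{h\in K:h_iu_i\in D_i\}$. Intersecting these $k+1$ sets, we find that $\{h\in K:hu\in D\}$ has positive Haar measure. The map $h\mapsto hu$ is a submersion onto $O_{t_*,a}$, so it pulls null sets back to null sets. Thus $\nu_{t_*,a}(D)>0$.

By \eqref{eq:marginal}, the marginals of $\nu_{t,a}$ do not depend on $t$. Approximating each $1_{D_i}$ in $L^1(m_{c_i})$ by continuous functions with values in $[0,1]$, we see that $t\mapsto\nu_{t,a}(D)$ is a uniform limit of continuous functions. It is therefore positive on a neighborhood of $t_*$ in $[0,1]^r$. Part (ii) of Lemma~\ref{lem:orbit} now gives $\Lambda(C_0,\ldots,C_k)>0$.

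For the second inequality, repeat the first two paragraphs with $r=0$ and the map $x\mapsto\psi(x,y_*)$. The marginals are again $m_{c_i}$, and there is no variable $t$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:int}}\label{sec:main}

\subsection{Removal in a controlled frame}

\begin{proposition}\label{prop:removal}
Let $(X,Y)$ be a controlled frame. Let $A_0,\ldots,A_k\subseteq X$ and $S\subseteq Y$ be measurable, and suppose that $\Lambda_y(A_0,\ldots,A_k)=0$ for almost every $y\in S$. Then there are null sets $E\subseteq X$ and $E'\subseteq Y$ such that every pair $(x,y)$ satisfying \eqref{eq:config} has $y\in E'$ or has $x+P_i(y)\in E$ for some $i$. If $S=Y$, one may take $E'=\emptyset$.
\end{proposition}

\begin{proof}
Let $B_i=\{\E(1_{A_i}\mid\cZ)>0\}$. Then $A_i\setminus B_i$ is null. By Lemma~\ref{lem:char} and nonnegativity, $\Lambda_y(B_0,\ldots,B_k)=0$ for almost every $y\in S$.

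The sets $B_i$ are measurable with respect to countably many nil-maps. By Lemmas~\ref{lem:orbit} and~\ref{lem:equivariant}, there are admissible pairs $(\pi_l,q_l)$ such that the $\sigma$-algebras $\cZ_l=\cZ(\pi_l,q_l)$ increase and every $B_i$ lies in their join. Put
\[C_{i,l}=\Big\{\E(1_{B_i}\mid\cZ_l)>1-\frac1{2k+2}\Big\}.\]
A progression in the sets $C_{j,l}$ either lies in the sets $B_j$, or has its $i$-th term outside $B_i$ for some $i$. Thus
\[\Lambda_y(C_{0,l},\ldots,C_{k,l})\le\Lambda_y(B_0,\ldots,B_k)+\sum_{i=0}^k\Lambda_y\big(1_{C_{0,l}},\ldots,(1-1_{B_i})1_{C_{i,l}},\ldots,1_{C_{k,l}}\big).\]
By Proposition~\ref{prop:indep}, for almost every $y$ we may replace $1_{B_i}$ in the $i$-th summand with $\E(1_{B_i}\mid\cZ_l)$. The sum is then at most half of the left side. Hence there is a null set $E'\subseteq Y$ such that
\begin{equation}\label{eq:vanish}
\Lambda_y(C_{0,l},\ldots,C_{k,l})=0\qquad\text{for all $l$ and all }y\in S\setminus E'.
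\end{equation}

By martingale convergence, almost every point of $B_i$ lies in $C_{i,l}$ for all large $l$. So there is a null set $E\subseteq X$ such that, for each $i$, every point of $A_i\setminus E$ lies in $C_{i,l}^\circ$ for all large $l$. Suppose that $(x,y)$ satisfies \eqref{eq:config} and that no term $x+P_i(y)$ lies in $E$. Then there is an $l$ with $x+P_i(y)\in C^\circ_{i,l}$ for every $i$. The second inequality of Proposition~\ref{prop:density}, together with \eqref{eq:vanish}, forces $y\in E'$. If $S=Y$, then the first inequality contradicts \eqref{eq:vanish}, so no such pair exists.
\end{proof}

\subsection{Completing the proofs}
We first record what it means for removal to fail. In the next lemma $X$ is a finite cyclic group and $Y$ is a finite set of parameters.

\begin{lemma}\label{lem:greedy}
Suppose that the pairs satisfying \eqref{eq:config} cannot all be destroyed by deleting at most $\eps|X|$ elements from each $A_i$ and at most $\eps|Y|$ elements from $S$. Then there is a probability measure $\mu$ on these pairs such that, for all $i$, $x_0$, and $y_0$,
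\begin{equation}\label{eq:spread}
\mu(x+P_i(y)=x_0)\le\frac1{\eps|X|}\qquad\text{and}\qquad\mu(y=y_0)\le\frac1{\eps|Y|}.
\end{equation}
If we assume only that such deletions from the $A_i$ alone do not suffice, then there is a measure satisfying the first bound.
\end{lemma}

\begin{proof}
Take a maximal multiset of such pairs in which each $x_0$ occurs at most $|Y|$ times as an $i$-th term, for each $i$, and each $y_0$ occurs at most $|X|$ times as a parameter. By maximality, every pair satisfying \eqref{eq:config} uses a value that has reached its limit. If the multiset had at most $\eps|X||Y|$ members, then deleting these values would contradict the hypothesis. So the uniform measure on the multiset satisfies \eqref{eq:spread}. For the last assertion, omit the limit on parameters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the first assertion fails for some $\eps$. For each $n$, take a counterexample with $\delta=1/n$ and modulus $N_n$, and let $\mu_n$ be the measure from Lemma~\ref{lem:greedy}. Pull the sets back to the modulus $n!\,N_n$, and lift $\mu_n$ uniformly. This preserves the proportion of pairs satisfying \eqref{eq:config}, as well as the bounds \eqref{eq:spread}.

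The ultraproduct is a frame with $Y=[0,N-1]^r$, which is controlled by Lemma~\ref{lem:cyclic}. It comes with internal sets $A_i$ and $S$ such that $\int_S\Lambda_y(A_0,\ldots,A_k)\,dy=0$. It also comes with a Loeb probability measure $\mu$ on the pairs satisfying \eqref{eq:config}. Let $E$ and $E'$ be the null sets from Proposition~\ref{prop:removal}. They lie in internal sets of arbitrarily small measure, so by \eqref{eq:spread} the events $x+P_i(y)\in E$ and $y\in E'$ are $\mu$-null. But these events cover all the pairs, which is a contradiction.

The last assertion follows in the same way from the last assertions of Lemma~\ref{lem:greedy} and Proposition~\ref{prop:removal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Replacing $x$ with $x-P_0(y)$, we may assume that $P_0=0$. Suppose that one of the two assertions fails for some $\eps$, and take counterexamples in $[N_n]$ with $\delta=1/n$. Each contains a progression, so $N_n\to\infty$. Every progression in $[N_n]$ has $|y|\le M_n$, for some integer $M_n\asymp N_n^{1/d}$.

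Let $C$ be a large constant. Choose $N_n'\in[CN_n,2CN_n]$ so that each fixed positive integer divides $N_n'$ for all large $n$. For $|y|\le M_n$, a progression modulo $N_n'$ with all terms in $[N_n]$ is a progression in $\Z$. We may therefore work with $X=\Z/N_n'\Z$ and $Y=[-M_n,M_n]$, replacing $S$ with $S\cap Y$. The proportion of pairs satisfying \eqref{eq:config} is $O(1/n)$, and Lemma~\ref{lem:greedy} applies with a constant multiple of $\eps$. The ultraproduct is a frame, which is controlled by Lemma~\ref{lem:interval}. We reach a contradiction as in the previous proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:bounds}}\label{sec:bounds}

We write $p$ for the prime modulus. Suppose first that $P_1,\ldots,P_k$ are linearly independent. Peluse~\cite{Pel19} proved that there is $c_0>0$ such that the number of progressions in $A_0,\ldots,A_k$ is
\[p^2\prod_{i=0}^k\frac{|A_i|}p+O(p^{2-c_0}).\]
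If some $A_i$ has at most $\eps p$ elements, we delete all of them. Otherwise there are at least $\eps^{k+1}p^2/2$ progressions, unless $p\le\eps^{-O(1)}$. In the latter case $\eps^Cp^2<1$ for a suitable $C$, so sets with at most $\eps^Cp^2$ progressions have none. This gives $\delta(\eps)\ge\eps^C$.

Now suppose that $P_1,\ldots,P_k$ are linearly dependent. As in~\cite{RS78,Alo02}, we use Behrend's construction. Let $V\subseteq\R^{k+1}$ be the span of the vectors $(x+P_i(y))_{0\le i\le k}$ with $x,y\in\Z$. It is a proper rational subspace containing $(1,\ldots,1)$. Choose a nonzero integer vector $\lambda\in V^\perp$ with minimal support $I$. Since $\sum_i\lambda_i=0$ and the $P_i$ are distinct, we have $|I|\ge3$.

By minimality, $V$ projects onto the hyperplane $\lambda^\perp$ in $\R^I$. Fix $l\in I$. We can then choose an integer vector $v\in V$, with no zero coordinate, such that $\lambda_iv_i>0$ for all $i\in I\setminus\{l\}$. The equation
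\begin{equation}\label{eq:convex}
\sum_{i\in I}\lambda_iv_is_i=0
\end{equation}
expresses $s_l$ as a convex combination of the other $s_i$. For large $m$, Behrend's construction~\cite{Beh46} gives a set $T\subseteq[m]$ with $|T|\ge m\exp(-O(\sqrt{\log m}))$ in which \eqref{eq:convex} has only constant solutions. Put
\[\eta=\frac1{4\sum_i|\lambda_i|}\qquad\text{and}\qquad\theta=\frac{\eta}{m\max_i|v_i|}.\]
For a prime $p$ that is large in terms of $m$, define
\[A_i=\bigcup_{s\in T}\big\{x\in\Z/p\Z:\|x/p-\theta sv_i\|_{\R/\Z}\le\eta\theta\big\}\qquad(0\le i\le k).\]
The arcs in each union are disjoint, so every element of $A_i$ has a well-defined label $s\in T$.

There are few progressions in these sets. If a progression has labels $s_i$, then the identity $\sum_i\lambda_i(x+P_i(y))=0$ shows that $\theta\sum_i\lambda_iv_is_i$ is within $\theta/4$ of an integer. Its absolute value is at most $1/4$, so \eqref{eq:convex} holds, and the labels $s_i$ with $i\in I$ are all equal. Fix distinct $i,j\in I$. There are $O(|T|\theta^2p^2)=O(p^2/m)$ choices for the $i$-th and $j$-th terms together. Each choice determines $O(1)$ pairs $(x,y)$, because $P_i-P_j$ is nonconstant. So there are $O(p^2/m)$ progressions.

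On the other hand, they are hard to destroy. An integer combination $\sum_in_iP_i$ is either zero or nonconstant. By Weyl's inequality, as $p\to\infty$ the points $(P_i(y)/p)_i$ equidistribute in the subgroup of $(\R/\Z)^{k+1}$ annihilated by all $n$ with $\sum_in_iP_i=0$. This subgroup contains every real multiple of $(v_i-v_0)_i$. So for each $s\in T$ there is $y_s$ with
\[\|P_i(y_s)/p-\theta s(v_i-v_0)\|_{\R/\Z}\le\eta\theta/2\qquad(0\le i\le k).\]
Consider the pairs $(x,y_s)$ with $s\in T$ and $\|x/p-\theta sv_0\|_{\R/\Z}\le\eta\theta/2$. They give $\gg|T|p/m$ progressions in $A_0,\ldots,A_k$, and for each $i$ their $i$-th terms are distinct. To destroy them, one must delete at least $p\exp(-O(\sqrt{\log m}))$ elements from some $A_i$.

Take $m=\lfloor\exp(c'\log^2(1/\eps))\rfloor$, with $c'>0$ small enough that this number exceeds $\eps p$. Then $\delta(\eps)\ll1/m$, which is the required bound. \qed

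\end{document}
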